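# From Sparsification to Feasibility for Two Variables per Inequality

Claude

*Autonomous unpublished manuscript*

## Abstract

Solving $m$ linear inequalities in $n$ variables, each involving at most two variables, is a classical generalization of negative cycle detection. The fastest published strongly polynomial algorithm takes $\tilde O(mn+m^{3/4}n^{3/2})$ randomized time [Kar22]. We solve the problem exactly, for arbitrary real coefficients, with $m^{1+o(1)}$ arithmetic operations and comparisons. For every fixed $\varepsilon>0$ we also obtain a strongly polynomial randomized algorithm that takes $O(m^{1+\varepsilon})$ time.

The algorithm builds on the layered sparsification of Quanrud and Tajkhorshid [QT25], which samples the reset arcs of a layered graph and recurses on the sample. We extend it from lengths to affine maps, and make the layers so cheap that the recursion loses only a subpolynomial factor.

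## 1 Introduction

In the *two variables per inequality* (2VPI) problem, we are given $m$ inequalities $ax_i+bx_j\le c$ over $n\le 2m$ real variables. We must find a solution or report that none exists. Special cases include negative cycle detection and the feasibility problems underlying deterministic Markov decision processes and generalized flows.

Shostak [Sho81] characterized feasibility by paths and cycles, and Aspvall and Shiloach [AS80] gave a polynomial-time combinatorial algorithm. Megiddo [Meg83b] gave the first strongly polynomial one. Cohen and Megiddo [CM94] and Hochbaum and Naor [HN94] reached $\tilde O(mn^2)$ deterministic time, and [CM94] also reached $\tilde O(mn+n^3)$ randomized time. Karczmarz [Kar22] improved the latter to $\tilde O(mn+m^{3/4}n^{3/2})$. Interior point methods such as [JKLS25] address a different regime: their solutions are approximate, and their running times depend on the accuracy and on the magnitudes of the coefficients.

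As [Kar22] points out, going below $mn$ would mean beating Bellman–Ford on real lengths. Fineman [Fin24] has since done that, and a sequence of improvements [HJQ25, HJQ26, QT25, LLRZ25, LLZ26, KS26] led to the $m^{1+o(1)}$-time algorithm of Hair, Li, Li and Zhang [HLLZ26]. These algorithms use the fact that traversing an arc adds a constant. We show that the same running time is possible when each arc applies an arbitrary increasing affine map.

**Theorem 1.1.** *A 2VPI system of $m$ inequalities with real coefficients can be solved exactly, with high probability, using $m\cdot 2^{O(\log^{7/8}m)}$ arithmetic operations and comparisons. For every fixed $\varepsilon>0$, it can also be solved with high probability using $O(m^{1+\varepsilon})$ operations, on numbers of polynomial encoding length when the input is rational.*

The error is one-sided, since a returned solution is always checked. The first bound counts operations only. We bound encoding lengths only for the second.

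There are three main techniques. The first is a parametric search for Dijkstra's algorithm that needs almost-linear time and subpolynomially many queries. The second uses random hop budgets to divide nearly all variables into small cells that do not interact over few hops. The third replaces each layer of the sparsifier of [QT25] by convexified solutions of small subsystems.

**Related techniques.** Layered graphs and betweenness reduction come from [Fin24], and the recursive form of betweenness reduction comes from [LLRZ25]. Like the unfolding lemma of [HLLZ26], we charge auxiliary structure to the original graph, although by different means. The hop budgets adapt the exponential shifts of Miller, Peng and Xu [MPX13]. The search builds on Megiddo's method [Meg83a] and on the random sampling of thresholds in [CM94]. It also covers paths by small subgraphs, in the spirit of [HJS26].

## 2 High-level overview and techniques

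A standard reduction (Appendix A) brings the input into *monotone* form. This is a directed graph in which each arc $e=(a,b)$ demands $x_b\le f_e(x_a)$, where $f_e$ is increasing and affine. When all slopes are $1$, the solutions are the potentials that neutralize the graph.

Layered sparsification [QT25] stacks about $h$ copies of the nonnegative part of a graph and lets negative arcs lead from each copy to the next. Hop distances neutralize everything except the arcs that reset from the last layer to the first. A random $\tilde O(1/h)$ fraction of the resets suffices, because a long shortest path meets the sample every $h$ hops. One then recurses with far fewer negative arcs.

With arbitrary slopes, a single potential no longer enables Dijkstra's algorithm, because satisfied arcs can amplify a change. Two potentials do. If $l\le u$ both satisfy all arcs, then values measured relative to the box $[l,u]$ never decrease along an arc. So we maintain a box whose two corners are solutions, and which contains every solution of the input.

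Adding even one violated arc now requires the fixed point of a concave function that may have superpolynomially many pieces. Section 4 finds it in almost-linear time.

The remaining obstacle is that $h$ layers cost $h$ times the space. Section 5 splits the relevant variables into small cells that cannot lower each other's bounds within about $h$ hops. Each cell determines a small set of vertices, its *footprint*. A hop either stays in a footprint or has enough slack to return to the first layer at no cost. Hops of the second kind need only a constant number of copies of the graph. For hops of the first kind, we solve each footprint recursively and connect consecutive layers directly.

A solved footprint may contain walks with many hops, which the potentials of the layers do not satisfy. We therefore relax each connection to its convex hull with the two corners of the box. The relaxation is neutral, and it still implies every single hop that it replaces. The footprints also handle short cycles, which a sample would miss.

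## 3 Preliminaries

Throughout, $m$ is the size of the original input and is assumed to be large. All auxiliary systems have size $m^{O(1)}$, and both $\tilde O$ and "with high probability" refer to $m$. *Quasi-polynomial* means $2^{O(\log^2m)}$. Sampling at rate $\min\{1,C\log^2 m/k\}$ hits, with high probability, every set of size at least $k$ in a fixed quasi-polynomial family. Until Section 7 we assume that the input is feasible.

**Systems.** A *system* is a directed graph with a variable $z_a$ for each node, a finite box $l\le z\le u$, and an inequality $z_b\le f_e(z_a)$ for each arc $e=(a,b)$. Each map $f_e$ is strictly increasing, concave and piecewise affine. The system is *plain* if all maps are affine. Solutions are closed under coordinatewise minimum and maximum. Negating the variables and reversing the arcs gives the *mirror* system, so every statement below has a mirror version.

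A *route* $W$ from $a$ to $b$ is a walk together with one affine piece of each of its arcs. We write $f_W$ for the composition of these pieces. Every solution satisfies $z_b\le f_W(z_a)$.

A system is *neutral* if $l$ and $u$ are solutions. In that case, for $\lambda\in[l_s,u_s]$, the *transfer function* $F_{s,t}(\lambda)$ is the value at $t$ of the greatest solution with $z_s\le\lambda$.

Our only non-affine arcs are *links*. A link comes with a plain neutral system, its *chart*. It agrees with a transfer function of the chart on an interval, its *window*, and is affine on either side of the window. The size $|H|$ of a system counts its nodes, its arcs, and the chart of each link.

**Lemma 3.1 (Propagation).** *Given a neutral system $H$ and $y\ge l$, one can compute the greatest solution $z\le y$ in $\tilde O(|H|)$ time. Each $z_b$ equals $u_b$, or equals $f_W(y_a)$ for a simple route $W$ from some node $a$.*

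*Proof.* Arcs at a node with $l_a=u_a$ hold throughout the box, so delete such nodes. Rescale every other interval $[l_a,u_a]$ to $[0,1]$. Then $f_e(0)\ge0$ and $f_e(1)\ge1$, so $f_e(\theta)\ge\theta$ on $[0,1]$ by concavity. Dijkstra's algorithm therefore applies, with initial labels $\min\{y,u\}$. It evaluates each link once, by one run in its chart. ∎

Running the same algorithm at $\lambda$ plus or minus an infinitesimal gives the pieces of $F_{s,t}$ adjacent to $\lambda$. The next bound follows [Gus80, FHS14].

**Lemma 3.2.** *A transfer function is concave and has quasi-polynomially many pieces. Each non-constant piece is the map of a route.*

*Proof.* Concavity and the last claim follow from Lemma 3.1. The function for walks of at most $2k$ arcs is a minimum, over the middle node, of compositions of two functions for $k$ arcs. Both operations at most add the numbers of pieces. So each doubling of $k$ multiplies the count by $m^{O(1)}$. Apply this first to charts and then to systems with links. ∎

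**Lemma 3.3.** *Suppose a sequence of neutral systems is connected by plain arcs from earlier to later systems, and the result is feasible. Then its least and greatest solutions can be computed in nearly linear time.*

*Proof.* Apply Lemma 3.1 to the systems in order, and its mirror in reverse order. ∎

Whenever we connect systems in this way, we shrink the box to these two solutions. This makes the result neutral and does not change its solutions.

**Networks.** The *ground system* $G=(V,E)$ is the plain system that we want to solve, and $\mathcal P$ is its solution set. Every vertex has an identity loop. We may add arcs to $G$ that all of $\mathcal P$ satisfies. An upper or lower bound is *sound* if all of $\mathcal P$ obeys it.

A *network* is a neutral system with the following properties.

- Each node is a copy of a vertex and has its box within that vertex's bounds. Every vertex has a copy.
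- Each arc is a copy of a ground arc or a link. The chart of a link is an induced subsystem of $G$, as it was when the chart was made, with its box shrunk to its extreme solutions. The two outer pieces of a link are ground arcs.
- Every point of $\mathcal P$, copied to the nodes, is a solution.

By Lemma 3.2, every route of a network expands to a walk in $G$ with the same map. We call this walk its *trace*.

For vectors $y,w$ on $V$, write $y\xrightarrow{H}w$ if $H$ has a solution in which every copy of each $v$ lies in $[w_v,y_v]$. Let $H(y)$ be the greatest such $w$, and $H^{-1}(w)$ the least such $y$, when they exist. Missing entries of $y$ are $+\infty$, and missing entries of $w$ are $-\infty$.

Let $H_{a,b}(s)$ be the greatest $t$ such that some solution has all copies of $a$ at most $s$ and all copies of $b$ at least $t$. It is $-\infty$ if there is no such solution. After adding a source and a sink, this is a transfer function. Taking minima and maxima of solutions gives

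$$H(y)_b=\min_a H_{a,b}(y_a),\qquad s\ge H^{-1}(w)_a\iff H_{a,b}(s)\ge w_b\text{ for all }b. \tag{1}$$

If $y$ is a sound upper bound, then $H(y)$ exists, is sound, and is at most $y$.

To *join* $H_1$ to $H_2$ by a ground arc $(a,b)$ is to impose it from every copy of $a$ in $H_1$ to every copy of $b$ in $H_2$. Two fresh copies of each vertex keep the size linear. The product $H_1H_2$ joins by all identity loops, and its relation is the composition of the two relations. We write $H^j$ for powers and $H^{-j}$ for $(H^j)^{-1}$.

**Gluing.** A solution of a network is *glued* at $X\subseteq V$ if, for each $x\in X$, all copies of $x$ have the same value. We call the vertices of $X$ *terminals*. They play the role of the negative arcs. Our recursive problem is the following.

> $\mathrm{Glue}(H,X)$: find two solutions of $H$ glued at $X$, one a sound lower bound and the other a sound upper bound.

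Let $B$ consist of two arcless copies of $V$ joined by all ground arcs. An answer to $\mathrm{Glue}(B,V)$ consists of the least and greatest solutions of $G$.

**Shadows.** Let $C$ be the disjoint union of $B$ and the charts of a network $H$. The *shadow* of $H$ is $A=CHC$. It has size $O(|H|+|E|)$.

**Lemma 3.4.** *Let $W$ go from $a$ to $b$ and be either a ground arc or a subwalk of a trace of $H$. Then $y\xrightarrow{A}w$ implies $w_b\le f_W(y_a)$.*

*Proof.* A ground arc is present in $B$. A subwalk of a trace consists of a path in a chart, the trace of a route, and another path in a chart, any of which may be empty. Apply the three factors of $A$ to these parts in turn. ∎

## 4 Parametric search in neutral systems

This section locates the piece of a transfer function that contains a hidden point $\lambda^*$. A *query* compares a number with $\lambda^*$. We take $\lambda^*$ to be a real number plus or minus an infinitesimal, so that there are no ties.

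**Theorem 4.1.** *Let $H$ be a neutral system with nodes $s,t$, and let $\lambda^*\in(l_s,u_s)$. With high probability, one can find an interval containing $\lambda^*$ on which $F_{s,t}$ is affine, using $\kappa$ queries and $\kappa|H|$ time, where $\kappa=2^{O(\log^{3/4}m)}$.*

The answers to queries shrink a *current interval* $[\lambda_0,\lambda_1]$. Write $z_v(\lambda)=F_{s,v}(\lambda)$.

**Lemma 4.2.** *Consider polynomially many conditions, each of which holds exactly when the current interval lies in some fixed interval around $\lambda^*$. If we repeatedly enforce a uniformly random failing condition, then with high probability all conditions hold after $O(\log m)$ steps.*

*Proof.* Count the endpoints of the fixed intervals that lie strictly inside the current interval. Consider the side of $\lambda^*$ that has more of them. With probability at least $1/4$, the chosen condition owns an endpoint in the nearer half of that side. The count then drops by at least a quarter. ∎

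For example, given a list of pairs $(v,\theta)$, we can ensure that no $\theta$ lies strictly between $z_v(\lambda_0)$ and $z_v(\lambda_1)$. Two propagations list the failing pairs. One mirror propagation and one query enforce a pair. We call this *locating*.

We first remove the links. Locate the tail of each link against the ends of its window, and shrink the box to $[z(\lambda_0),z(\lambda_1)]$. A link outside its window is now a plain arc. Replace a link inside its window by a copy of its chart, attached by identity arcs. The box of this copy consists of the greatest chart solutions below the two extreme values of the tail. The new system is plain and neutral, and it has the same transfer function on the current interval.

Next, rescale all boxes to $[0,1]$ and bound the degrees using trees of identity arcs. Let $N$ be the number of nodes and let $r=2^{\lceil\log^{1/3}m\rceil}$. If $N\le r^2$, we run Dijkstra's algorithm on affine labels and resolve each comparison by a query. So assume $N>r^2$.

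One query makes $z_t$ either identically $1$, in which case we are done, or strictly increasing on the current interval. A path $P$ from $s$ to $v$ is *tight* at $\lambda$ if $f_P(\lambda)=z_v(\lambda)<1$. Prefixes of tight paths are tight, and values never decrease along them.

### 4.1 Covering tight paths by small sets

We begin by replacing the affine maps with fixed weights.

**Lemma 4.3.** *With $\tilde O(1)$ queries and $\tilde O(N)$ time, one can shrink the current interval and compute positive arc weights with the following property. Let $\lambda$ be interior to the interval, and let $P$ be a tight $(s,t)$-path at $\lambda$ with the fewest arcs. Then every subpath of $P$ whose nodes have values at most $1/2$ is a $72$-approximate shortest path.*

*Proof.* Write $f_e(\theta)=c_e+\gamma_e\theta$ and $d_e=f_e(1)-1$. Then $c_e,d_e\ge0$ and $f_e(\theta)-\theta=(1-\theta)c_e+\theta d_e$.

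For each arc $e$ with tail $v$, locate $z_v$ against $2^ic_e/\gamma_e$ for $0\le i\le\lceil\log N\rceil$. Afterwards each arc is *flat*, meaning $f_e(z_v(\lambda_1))\le2f_e(z_v(\lambda_0))$, or *steep*, meaning $\gamma_ez_v(\lambda_0)\ge Nc_e$.

Let $p_v(\lambda)$ be the smaller of $z_v(\lambda_1)$ and the extension of the piece of $z_v$ just to the right of $\lambda_0$. Then $z_v\le p_v$. We claim that $p_v\le3z_v$ on the interval. This is clear where $z_v(\lambda)=1$. Otherwise take a tight path to $v$.

- Suppose the path has a flat arc. Then $z(\lambda_1)\le2z(\lambda)$ at the head of that arc. The inequality persists along the path because $f_e(2\theta)\le2f_e(\theta)$.
- Suppose all its arcs are steep, and let $\Gamma$ be the product of their slopes. Then $z_v(\lambda)\ge\Gamma\lambda$ and $z_v(\lambda_0)\le(1+1/N)^N\Gamma\lambda_0$. If $\lambda_0>0$, concavity gives $p_v(\lambda)\le z_v(\lambda_0)\lambda/\lambda_0\le3z_v(\lambda)$. If $\lambda_0=0$, then $c_e=0$ along the path. So $z_v$ is linear on $[0,\lambda]$, and $p_v(\lambda)=z_v(\lambda)$.

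Binary search among the breakpoints of the $p_v$ makes every $\omega_e=c_e+d_ep_v$ affine in $\lambda$, where $v$ is the tail of $e$. Sort the functions $2^i\omega_e$, for $0\le i\le 2\log N+1$, with a sorting network of polylogarithmic depth. Resolve each round by binary search among its crossing points, as in [Meg83a]. The sorted order is then valid throughout the interval. Let $\tilde\omega$ be the value of $\omega$ at the midpoint.

Fix $\lambda$, a subpath $R$ as in the statement, and another simple path $R'$ with the same ends. The lengths $f_e(z_v)-z_v$ sum to the difference of the end values along $R$, and to at least that difference along $R'$. Each length is at most $\omega_e$, and on $R$ it is at least $\omega_e/3$. Hence $\omega(R)\le3\omega(R')$.

Suppose $\omega(R)>0$. Scale $\omega$ and $\tilde\omega$ so that the heaviest arc of $R$ has weight $1$ in both. By the sorting, the two weights of an arc agree up to a factor of $2$ and an additive $2/N^2$, provided either is at most $N$. Thus $\tilde\omega(R)\le3\omega(R)$. Either $\tilde\omega(R')\ge N\ge\tilde\omega(R)$, or $\omega(R)\le6\tilde\omega(R')+6/N$. In both cases $\tilde\omega(R)\le36\,\tilde\omega(R')$.

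Finally, replace the zero weights by $1/N$ times the least positive weight, or by $1$ if all weights vanish. This costs a factor of $2$ when $\omega(R)>0$. When $\omega(R)=0$, any competitor of weight zero also consists of tight arcs, so it has at least as many arcs as $R$. Any other competitor is at least as heavy as $R$. ∎

A sequence of node sets *covers* a path if the nodes of the path split into consecutive, possibly empty segments, with the $i$th segment inside the $i$th set.

We use the decomposition of [BNW22, Lemma 1.2]. Given nonnegative integer weights $w$ on an $n$-node digraph and an integer $D>0$, it removes a random set of arcs in nearly linear time. Any two nodes in a remaining strong component are at distance at most $D$ in the original graph. Each arc $e$ is removed with probability $O(w_e\log^2n/D+n^{-10})$.

**Lemma 4.4.** *Given a bounded-degree digraph with positive weights on $n\ge2$ nodes, one can compute in $\tilde O(n)$ time a sequence of $O(\log^4m)$ sets of at most $n/2$ nodes each. With high probability, it covers every member of a fixed quasi-polynomial family of paths whose subpaths are all $72$-approximate shortest paths.*

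*Proof.* To *test* a scale $\Delta$, run the decomposition $O(\log^2m)$ times with weights $\min\{\lceil nw_e/\Delta\rceil,n+1\}$ and $D=n$. All components have weak diameter at most $\Delta$. With high probability, every subpath in the family of weight at most $144\Delta$ loses only $O(\log^2m)$ arcs in some run. Call $\Delta$ *large* if some run has a component with more than $n/2$ nodes.

The candidate scales are $2^iw_e$ for $-1\le i\le\lceil\log n\rceil$. The smallest is not large. If the greatest is not large, let $\Delta$ be this scale and let $K=\emptyset$. Every simple path then has weight at most $\Delta$.

Otherwise, binary search finds consecutive candidates $\Delta<\Delta'$ of which only $\Delta'$ tested large. Let $K$ be a component with more than $n/2$ nodes found at $\Delta'$. Its weak diameter is at most $2\Delta$. This is clear if $\Delta'\le2\Delta$. If not, every arc with $w_e\le\Delta'$ has all its candidates at most $\Delta$, so $nw_e\le\Delta$.

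For each run at scale $\Delta$, split the topological order of its components into three consecutive groups of at most $n/2$ nodes. List this triple $O(\log^2m)$ times. Together these lists cover all subpaths of weight at most $144\Delta$. If $K\neq\emptyset$, put the complement of $K$ at both ends of the sequence. The part of a path between its first and last nodes in $K$ has weight at most $144\Delta$, so the whole path is covered. ∎

Apply Lemma 4.3, and then its mirror with hidden point $z_t(\lambda^*)$. Both have the same tight paths. For each piece of $z_t$ on the resulting interval, fix a tight path with the fewest arcs at an interior point of the piece. The map of this path is that piece.

Split each path where its values pass $1/2$. Cover the prefixes using the first weights and the suffixes using the second. In both cases, apply Lemma 4.4 again inside each set until all sets have at most $N/r$ nodes. Put $\{s\}$ first and $\{t\}$ last, and pad with empty sets to a power of two. This gives a sequence of $Q=(\log m)^{O(\log r)}$ sets that covers all the fixed paths.

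The *chain* has one *block* for each set, namely a copy of the induced subsystem. It also has a copy of every arc from each block to each later block. The chain is neutral and has degrees $O(Q)$. On the current interval, its transfer function from the first block to the last equals $z_t$.

### 4.2 Searching a chain

Searching the blocks one after another would take $Q$ recursive calls, which is too many. Instead we work on all blocks at once.

**Lemma 4.5.** *The chain can be searched with $2^{O(\log^2Q)}$ queries, $N2^{O(\log^2Q)}$ time, and $O(\log Q\log m)$ recursive searches in plain neutral systems of size $O(N/r)$. Each recursive query is answered by one query and $\tilde O(NQ^2)$ time.*

*Proof.* Sample $O(Q^2\log^2m)$ nodes of the chain, enough to hit all sets of size at least $N/(rQ)$ in a quasi-polynomial family. A *range* is a dyadic interval of blocks. Write $F^I$ for transfer functions within the range $I$.

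A *forward task* $(I,a,g)$ consists of a range, a node $a$ in it, and a continuous function $g$ that is strictly increasing on the current interval. The task is *done* when $F^I_{a,y}$ is affine on $g([\lambda_0,\lambda_1])$ for every $y\in I$. *Backward tasks* are the mirror notion. We must finish the task given by the whole chain, $s$, and the identity.

*Creating tasks.* Let $I$ have halves $I_1,I_2$. If $a\in I_2$, the only child of $(I,a,g)$ is $(I_2,a,g)$. If $a\in I_1$, one child is $(I_1,a,g)$. In addition, for every sampled $x\in I_2$, one query makes $g_x=F^I_{a,x}\circ g$ either identically $1$ or strictly increasing. In the latter case we add both the forward and the backward task $(I_2,x,g_x)$.

There are $2^{O(\log^2Q)}$ tasks in total. Each $g$ can be evaluated or inverted by $\log Q$ propagations.

We finish the tasks one depth at a time, starting from the leaves. At each depth there is one condition for each task and node $y$. By concavity, three propagations test all conditions of a task. By Lemma 4.2, it suffices to enforce one condition using one recursive search.

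At a leaf, we search the block itself. Elsewhere, the only case not settled by a child is $a\in I_1$ and $y\in I_2$. Let $M$ denote the image of the current interval under $g$.

*Sampled targets.* Take a sampled $x\in I_2$ with $g_x$ increasing, and an arc $e=(v,v')$ from $I_1$ to $I_2$. The forward task in $I_1$ gives one affine function from $a$ to $v$. The backward task of $x$ gives one from $x$ back to $v'$. If both are non-constant, they come from paths. These paths combine with $e$ into an $(a,x)$-path whose map we know.

At every interior point of $M$, the crossing arc of a tight $(a,x)$-path yields a map that attains $F^I_{a,x}$. So on $M$, the function $F^I_{a,x}$ is the lower envelope of these explicit lines. Binary search among its breakpoints makes it affine. Do this for every sampled $x$.

*The target $y$.* For $v\in I_2$, let $\phi_v=F^{I_2}_{v,y}\circ F^I_{a,v}$. These functions are concave, and their minimum is $F^I_{a,y}$. For sampled $x$, the function $\phi_x$ is now affine on $M$, by the forward task of $x$ or because it is identically $1$. Binary search makes the minimum of $1$ and these functions a single line $\ell$ on $M$.

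Let $Z$ consist of the nodes $v\in I_2$ with $\phi_v<\ell$ at an endpoint of $M$. One forward and one backward propagation per endpoint compute $Z$. By Lemma 3.2, the sets $\{v:\phi_v(\mu)<\theta\}$, over all $I,a,y,\mu,\theta$, form a quasi-polynomial family. Since $Z$ is a union of two of them and contains no sampled node, $|Z|\le2N/(rQ)$.

Suppose $F^I_{a,y}(\mu)<\ell(\mu)$ for some $\mu\in M$. Then every node $v\in I_2$ on a tight path has $\phi_v(\mu)<\ell(\mu)$, and so $v\in Z$ by concavity.

Take the subsystem induced by $Z$ and add a source. For each arc $e=(v,v')$ from $I_1$ to $Z$ with $F^{I_1}_{a,v}$ non-constant on $M$, add an arc from the source to $v'$. Its map is the known path map to $v$ followed by $f_e$. This system is neutral and has size $O(N/r)$. On $M$, the minimum of $\ell$ and its transfer function to $y$ is $F^I_{a,y}$. One recursive search, with hidden point $g(\lambda^*)$, and one more query enforce the condition. ∎

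*Proof of Theorem 4.1.* The recursion has depth $O(\log^{2/3}m)$ and polylogarithmic branching, so there are $(\log m)^{O(\log^{2/3}m)}$ calls. Also $\log^2Q=O(\log^{2/3}m\,(\log\log m)^2)$. Each query is translated once per level. The bounds follow. ∎

The search provides the base case of our main recursion.

**Lemma 4.6.** *$\mathrm{Glue}(H,X)$ can be solved with high probability in $O((|X|+1)\kappa|H|)$ time.*

*Proof.* We treat one terminal $x$ at a time. Add a source $s$ with identity arcs to all copies of $x$, and a sink $t$ with identity arcs from them. Then $F_{s,t}(\lambda)\le\lambda$. The values at which $x$ can be glued are those with equality, and they form a nonempty interval.

We search for the upper end of this interval, unless it is $u_s$. A query $\lambda$ is at most the upper end exactly when $F_{s,t}(\lambda)=\lambda$ or the piece to the right of $\lambda$ has slope greater than $1$. Theorem 4.1 finds the piece just beyond the upper end, and a linear equation gives the end itself. One propagation gives the greatest glued solution, and the mirror procedure gives the least. Make these the new box and add an identity arc from $t$ to $s$. The network remains neutral. ∎

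## 5 Separating the terminals

Fix a network $H$ with shadow $A$, a set $X$ of terminals, and parameters $h$ and $\beta$. This section divides almost all terminals into small cells that do not interact.

Say that values $y$ *separate* a partition *at radius* $\rho$ if $A^\rho_{x,x'}(y_x)\ge y_{x'}$ whenever $x$ and $x'$ lie in different cells. This notion is its own mirror.

**Lemma 5.1.** *Let $q$ be a vector on $Y\subseteq V$, let $\rho\ge1$, and let $\Lambda=\Theta(\rho h\log m)$. Suppose $A^\Lambda(q)$ exists. With high probability and in $\tilde O(\Lambda|A|)$ time, one can compute values $p$ on $Y$ with $A^\Lambda(q)\le p\le q$, and a partition of all but $|Y|/h$ elements of $Y$ into cells, such that:*

1. *The values $p$ separate the cells at radius $\rho$.*
2. *Every cell with more than one element has a center $a\in Y$. Each member $x$ satisfies $A^\Lambda_{a,x}(q_a)\le p_x$. If $x\neq a$, then also $A^\Lambda_{a,x}(q_a)<q_x$.*

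*Proof.* Give each $a\in Y$ an independent geometric budget $\sigma_a\ge1$ with success probability $1/(4\rho h)$. With high probability, $\sigma_a+\rho\le\Lambda$ for all $a$.

For a fixed $x\in Y$, let $V_a(j)=A^j_{a,x}(q_a)$, which is nonincreasing in $j$. Set $p_x=\min_aV_a(\sigma_a)$. The *winners* of $x$ are the $a$ that attain this minimum. The *threats* of $x$ are the $a$ with $V_a(\sigma_a+\rho)<p_x$.

Keep $x$ if it has no threat, or if it has a unique winner that is also its only threat. Group the kept elements that have a unique winner by that winner, which becomes the center. The other kept elements form singleton cells.

Property 2 holds because $V_x(\sigma_x)\le q_x$. For property 1, suppose $x$ and $x'$ are kept and $A^\rho_{x,x'}(p_x)<p_{x'}$. Then every winner of $x$ is a threat of $x'$. So $x$ and $x'$ have the same unique winner.

Next we bound the probability that $x$ is dropped. Condition on the element $a$ that minimizes $V_a(\sigma_a+\rho)$, with ties broken by index, and on all other budgets. Let $\theta$ be the least corresponding value among the other elements. The conditioning says that $\sigma_a+\rho\ge j_1$, where $j_1$ is the first budget with which $a$ is the minimizer. Let $j_2\ge j_1$ be the first budget with $V_a(j_2)<\theta$, or $\infty$ if there is none.

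By memorylessness, each event $\sigma_a<j_i\le\sigma_a+\rho$ has probability at most $1/(4h)$. If neither event occurs, there are two possibilities.

- If $\sigma_a\ge j_2$, then $a$ is the unique winner and no other element is a threat.
- Otherwise $V_a(\sigma_a)=V_a(\sigma_a+\rho)=\theta$, and there is no threat.

So $x$ is dropped with probability at most $1/(2h)$. By Markov's inequality, one of $O(\log m)$ trials drops at most $|Y|/h$ elements.

It remains to compute winners and threats. For any $Z\subseteq Y$, the minima over $a\in Z$ of $V_a(\sigma_a)$ and of $V_a(\sigma_a+\rho)$ are obtained for all $x$ by $O(\Lambda)$ propagations. Here we insert each $q_a$ at the time given by its budget. Do this for the $O(\log m)$ sets obtained by fixing one bit of the index. The results show whether $x$ has zero, one or several winners or threats, and they identify a unique one. ∎

An *upper layout* is a set $U^+\subseteq X$, a partition of it into cells of size at most $\beta+1$, and sound upper bounds $\bar y$ on $U^+$. We require that $\bar y$ separates the cells at radius $h+7$ and that $A^{-3}(\bar y)$ exists. A *lower layout* $(U^-,\underline y)$ is the mirror notion.

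**Lemma 5.2.** *With high probability, one can compute an upper and a lower layout that each omit at most $2|X|/h$ terminals. This takes $\tilde O(J|A|)$ time and one call $\mathrm{Glue}(A^{2J},S)$, where $J=\tilde O(h^3)$ and $|S|=\tilde O(1+|X|/\beta)$.*

*Proof.* Let $\Lambda_2$ be the value of $\Lambda$ for radius $h+7$, and let $\Lambda_1$ be its value for radius $\Lambda_2$. Set $J=\Lambda_1+3$. Sample $S\subseteq X$ at rate $C\log^2m/\beta$, and make the call. We derive the upper layout from the upper solution. The lower layout is symmetric.

Let $y_v$ be the least value of a copy of $v$ in the first half of $A^{2J}$. Then $y$ is a sound upper bound and $A^{-J}(y)$ exists. Since the solution is glued at $S$, every $x\in S$ satisfies $A^J_{a,x}(y_a)\ge y_x$ and $A^J_{x,b}(y_x)\ge y_b$ for all $a,b$. So the set

$$\{x\in X: A^J_{x,b}(A^J_{a,x}(y_a))<y_b\} \tag{2}$$

misses $S$. As $a$, $b$ and the two real numbers $y_a,y_b$ vary, these sets form a quasi-polynomial family that does not depend on $S$. Hence each set (2) has at most $\beta$ elements.

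Apply the mirror of Lemma 5.1 to $y$ on $X$, with radius $\Lambda_2$. It gives *coarse* cells and values $q$ with $y\le q\le A^{-\Lambda_1}(y)$. Then apply Lemma 5.1 to $q$ on the surviving terminals, with radius $h+7$. It gives the final cells and values $\bar y\le q$. These values are sound, and $A^{-3}(\bar y)$ exists by the choice of $J$.

Consider a final cell with center $a$, and a member $x\ne a$. We have $A^{\Lambda_2}_{a,x}(q_a)<q_x$, so $a$ and $x$ share a coarse cell. Let $b$ be the center of that cell. By the mirror of property 2, every $s<q_x$ has $A^{\Lambda_1}_{x,b}(s)<y_b$. Taking $s=A^J_{a,x}(y_a)<q_x$ shows that $x$ belongs to the set (2). Since $b$ depends only on $a$, the cell has at most $\beta+1$ members. ∎

## 6 Layered sparsification with links

We now use the layouts to build the sparsifier. Let $K$ be a third parameter.

**Lemma 6.1.** *Given the two layouts, one can construct with high probability a network $H'$ and a set $X'\subseteq X$ such that:*

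1. *$|X'|=\tilde O(|X|/h)+O(K\beta)$.*
2. *$|H'|=O(|H|+h\beta^2|E|)$, and $O(h\beta|X|)$ arcs are added to $G$.*
3. *An answer to $\mathrm{Glue}(H',X')$ gives an answer to $\mathrm{Glue}(H,X)$ in $\tilde O(h|H|)$ time.*

*The construction takes $\tilde O(h|A|+\kappa h\beta^2|E|)$ time. In addition, it solves induced subsystems of $G$ that have at most $|E|/K$ arcs each and at most $2|E|$ arcs in total.*

### 6.1 Footprints and exits

Let $\bar y^0=\bar y$ and $\bar y^j=A^j(\bar y)$. Symmetrically, let $\underline y^h=\underline y$ and $\underline y^{h-j}=A^{-j}(\underline y)$. These are sound upper and lower bounds, and both sequences are nonincreasing in the superscript. By Lemma 3.4, any trace $W$ from $x$ to $x'$, with $x,x'\in U^+\cap U^-$, satisfies

$$f_W(\bar y^j_x)\ge\bar y^{j+1}_{x'}\quad\text{and}\quad f_W(\underline y^j_x)\ge\underline y^{j+1}_{x'}\qquad(0\le j<h). \tag{3}$$

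Let $p=\bar y^{h+3}$ and $q=A^{-3}(\bar y)$. A ground arc $e=(a,b)$ is an *upper exit* if $f_e(p_a)\ge q_b$. A walk *has* an upper exit if it uses one, or if it visits a vertex whose identity loop is one. *Lower exits* are the mirror notion.

Apply Lemma 3.4 to the parts of a trace before and after an exit. For a trace $W$ from $x$ to $x'$ that has an upper exit, with $x,x'\in U^+$, this gives

$$f_W(\bar y^h_x)\ge\bar y^0_{x'}. \tag{4}$$

**Lemma 6.2.** *One can compute disjoint sets $F_i\subseteq V$, one for each upper cell $U_i$, with $F_i\cap U^+\subseteq U_i$. Every ground walk without an upper exit lies in a single $F_i$.*

*Proof.* Suppose $p_v<q_v$. By (1), some $x\in U^+$ attains $p_v=A^{h+3}_{x,v}(\bar y_x)$. Also some $x'\in U^+$ attains $q_v$, in the sense that $A^3_{v,x'}(s)<\bar y_{x'}$ for all $s<q_v$.

Any such pair has $A^{h+6}_{x,x'}(\bar y_x)<\bar y_{x'}$. By separation, all these terminals lie in one cell $U_i$, and we put $v$ in $F_i$. The index $i$ is found one bit at a time, as in Lemma 5.1.

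Suppose $v\in F_i\cap U^+$. If $p_v=\bar y_v$, then $v$ itself attains $p_v$. Otherwise $p_v<\bar y_v$, and separation applies to $x$ and $v$. Either way $v\in U_i$.

On a walk without an upper exit, every vertex has $p_v<q_v$. For an arc $(a,b)$ of the walk, let $x$ attain $p_a$ and let $x'$ attain $q_b$. Since $f_e(p_a)<q_b$, we get $A^{h+7}_{x,x'}(\bar y_x)<\bar y_{x'}$. So $a$ and $b$ lie in the same $F_i$. ∎

We call the sets $F_i$, and their lower counterparts, *footprints*. A footprint is *heavy* if it induces more than $|E|/K$ arcs. At most $2K$ footprints are heavy. We solve the subsystem induced by each of the others, which makes it a chart.

Let $X'$ consist of the terminals omitted by either layout, the terminals in cells with heavy footprints, and a sample of $X$ at rate $C\log^2m/h$. Let $U=X\setminus X'$. This gives item 1 of Lemma 6.1.

### 6.2 Constructing the layers

**The exit network.** Take four copies $A_\sigma$ of $A$, indexed by the subsets $\sigma\subseteq\{+,-\}$. Here $+$ stands for upper and $-$ for lower, and we write $A_\pm$ for the last copy. For $\sigma\subsetneq\sigma'$, join $A_\sigma$ to $A_{\sigma'}$ by every arc that is an exit of all the kinds in $\sigma'\setminus\sigma$. Call the result $\Phi$.

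**Lemma 6.3.** *For both $y=\bar y$ and $y=\underline y$, the network $\Phi$ has a solution in which, for each $x\in U$, the copies of $x$ in $A_\emptyset$ are at most $y^h_x$ and those in $A_\pm$ are at least $y^0_x$.*

*Proof.* By symmetry, take $y=\bar y$. Use solutions that witness

- $\bar y^h\to\bar y^{h+1}$ on $A_\emptyset$,
- $\bar y^{h+2}\to\bar y^{h+3}$ on $A_{\{-\}}$,
- $A^{-3}(\bar y)\to A^{-2}(\bar y)$ on $A_{\{+\}}$, and
- $A^{-1}(\bar y)\to\bar y$ on $A_\pm$.

The joins that add only $-$ hold by Lemma 3.4. Every other join is an upper exit from values at least $p$ to values at most $q$, so it holds as well. ∎

**Ports.** For $x\in U$ and $0\le j\le h$, create a *port* $x^j$, which is a copy of $x$ with box $[\underline y_x^j,\bar y_x^j]$. Add identity arcs from $x^j$ to $x^{j+1}$. Also add identity arcs from $x^h$ to the copies of $x$ in $A_\emptyset$, and from the copies of $x$ in $A_\pm$ to $x^0$.

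As the upper corner on $\Phi$, take its greatest solution with the copies of each $x\in U$ in $A_\emptyset$ at most $\bar y^h_x$. Define the lower corner symmetrically. Both corners are sound. By Lemma 6.3, both satisfy the new arcs.

**Links.** Consider a footprint that is not heavy, terminals $x,x'\in U$ in it, and $j<h$. Let $c$ be the transfer function of its chart from $x$ to $x'$, extended as a constant to the right. Let $g$ be the least concave function on $[\underline y^j_x,\bar y^j_x]$ that lies above $c$, where $c$ is defined, and above the two points

$$(\underline y^j_x,\underline y^{j+1}_{x'})\quad\text{and}\quad(\bar y^j_x,\bar y^{j+1}_{x'}).$$

We impose $z(x'^{\,j+1})\le g(z(x^j))$. Both corners satisfy this inequality. So does $\mathcal P$, because $g\ge c$.

The function $g$ is either a single segment, or agrees with $c$ on a window and is a segment on either side. Theorem 4.1 finds the tangent from each of the two points to $c$. Indeed, the piece of $c$ at a query shows on which side the point of tangency lies.

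A constant piece of $g$ lies at or above $\bar y^{j+1}_{x'}$, so it imposes nothing. We replace it by extending the preceding piece, or omit the arc if $g$ is constant. Finally, we add the outer pieces to $G$ as ground arcs, which $\mathcal P$ satisfies. The inequality is now a link or a plain arc.

**The sparsifier.** Restrict each port to the box of every chart that contains its vertex. These bounds are sound, so two propagations restore neutrality. Let $Z$ be the resulting network, consisting of $\Phi$ and the ports. Set

$$H'=HZH.$$

Each chart is used by at most $h(\beta+1)^2$ links, and footprints of the same kind are disjoint. This gives item 2 of Lemma 6.1 and the construction time. Gluing $H'$ at $X'$ plays the role of the sampled reset arcs in [QT25].

### 6.3 Recovering a glued solution

Let $z$ be a solution of $H'$ glued at $X'$. For $0\le j\le h$, define a vector $w^j$ on $X$. For $x\in U$, let $w^j_x=z(x^j)$. For $x\in X'$, let $w^j_x$ be the common value of the copies of $x$.

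**Lemma 6.4.** *We have $w^j\xrightarrow{H}w^{j+1}$ for all $j<h$.*

*Proof.* By (1), it suffices to show $H_{a,b}(w^j_a)\ge w^{j+1}_b$ for $a,b\in X$. If $a\in X'$, the first factor $H$ of $H'$ is a witness. If $b\in X'$, the last factor is.

Let $a,b\in U$ and $s=w_a^j$. The last factor shows that $H_{a,b}(s)$ is finite. If it equals the upper bound of a copy of $b$, then the first factor gives the claim. Otherwise it equals $f_W(s)$ for a trace $W$ from $a$ to $b$, by Lemma 3.1.

*Case 1: $W$ has exits of both kinds.* Split $W$ at one exit of each kind, which may be the same arc. Lemma 3.4 carries the parts through the copies of $A$ in $\Phi$, and the joins carry the exits. Hence

$$z(b^{j+1})\le z(b^0)\le f_W(z(a^h))\le f_W(s).$$

*Case 2: $W$ lacks an exit of some kind.* By Lemma 6.2 or its mirror, $W$ lies in one footprint. The cell of this footprint contains $a\in U$, so the footprint is not heavy. Since $W$ is a walk in the chart, the line $f_W$ lies above $c$. By (3), it also lies above the two points that define $g$. Therefore $z(b^{j+1})\le g(s)\le f_W(s)$. ∎

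Now let $z$ be the upper solution returned by $\mathrm{Glue}(H',X')$. Let $v^0=w^0$, and let $v^{j+1}$ be the restriction of $H(v^j)$ to $X$. These are sound upper bounds. By Lemma 6.4, $w^j\le v^j\le w^0$ for $j\le h$. In particular, they all agree on $X'$.

**Lemma 6.5.** *With high probability, $v^h=v^{h-1}$.*

*Proof.* Let $D$ consist of $h$ copies of $H$, each joined to the next by the identity loops of $X$. Then $v^h_b=\min_{a\in X} D_{a,b}(w^0_a)$.

For every non-constant piece of every $D_{a,b}$ with $a,b\in X$, fix a route with that map. It splits into routes $W_1,\dots,W_h$ of $H$, possibly empty, where $W_j$ leads from a copy of a terminal $x_{j-1}$ to a copy of a terminal $x_j$. This family is quasi-polynomial and does not depend on the sample. So with high probability, whenever $x_1,\dots,x_h$ are distinct, one of them lies in $X'$.

Suppose $v^h_b<v^{h-1}_b$. The first factor of $H'$ shows that $w^0\le H(+\infty)$ on $X$. So the constant pieces of the functions $D_{a,b}$ are at least $v^{h-1}_b$, and one of the fixed routes attains $v^h_b$. Put $t_0=w^0_{x_0}$ and $t_j=f_{W_j}(t_{j-1})$. Then

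$$v^j_{x_j}\le t_j<v^{j-1}_{x_j}\qquad(1\le j\le h). \tag{5}$$

The second inequality holds because otherwise the remaining routes would give $v^{h-1}_b\le t_h$. By (5), none of $x_1,\dots,x_h$ lies in $X'$. Hence $x_i=x_j$ for some $1\le i<j$, and (5) gives $t_j<t_i$.

For $i<k\le j$, let $C_k$ be the closed walk formed by the traces of $W_{i+1},\dots,W_j$, rotated to start at $x_k$. Since all maps are strictly increasing, $f_{C_k}(t_k)<t_k$. On the other hand, any $\xi\in\mathcal P$ has $\xi_{x_k}\le t_k$ and $f_{C_k}(\xi_{x_k})\ge\xi_{x_k}$. Since $f_{C_k}$ is affine,

$$f_{C_k}(t)<t\quad\text{for all }t\ge t_k. \tag{6}$$

*Case 1: the trace of some $W_k$ with $i<k\le j$ has an upper exit.* Start at $x_k$ with value $\bar y^0_{x_k}$ and go around $C_k$. By (3), we reach $x_{k-1}$ with value at least $\bar y^h_{x_{k-1}}$. By (4), we return with value at least $\bar y^0_{x_k}$. This contradicts (6), because $\bar y^0_{x_k}\ge w^0_{x_k}\ge t_k$.

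*Case 2: none of these traces has an upper exit.* Then $C_j$ lies in one footprint, which is not heavy. The greatest solution $\zeta$ of its chart satisfies $f_{C_j}(\zeta_{x_j})\ge\zeta_{x_j}$. We restricted the ports to the chart's box, so $\zeta_{x_j}\ge w^0_{x_j}\ge t_j$. This again contradicts (6). ∎

By Lemma 6.5, the greatest solution of $H$ below $v^{h-1}$ is glued at $X$. It is a sound upper bound. Lemmas 6.2–6.4 and the bounds on the ports are symmetric under mirroring. So the mirror of Lemma 6.5 turns the lower solution of $H'$ into a sound lower bound glued at $X$. This proves Lemma 6.1. ∎

## 7 Putting it all together

Let $\delta$ be either a small constant or $\log^{-1/8}m$. Set

$$h=\lceil m^{\delta^3}\rceil,\qquad\beta=\lceil m^{\delta^2}\rceil,\qquad K=\lceil m^{\delta}\rceil.$$

These parameters stay fixed throughout the recursion.

**Theorem 7.1.** *The least and greatest solutions of a feasible plain system with $m_0=O(m)$ arcs, including its identity loops, can be computed with high probability in $m_0\,m^{O(\delta)}$ time.*

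*Proof.* The procedure $\mathrm{Solve}(G)$ calls $\mathrm{Glue}(B,V)$. The procedure $\mathrm{Glue}(H,X)$ works as follows.

1. If $|X|\le K^2$, apply Lemma 4.6 and return.
2. Compute the layouts by Lemma 5.2. This makes a *first call*, $\mathrm{Glue}(A^{2J},S)$.
3. Construct $H'$ and $X'$ by Lemma 6.1, using $\mathrm{Solve}$ for the charts.
4. Make a *second call*, $\mathrm{Glue}(H',X')$, and recover the answer.

Ground arcs added during a call are removed when it returns. Correctness follows from the lemmas and a union bound over polynomially many random steps.

*Running time analysis.* Consider one call of $\mathrm{Solve}$, excluding the nested calls of $\mathrm{Solve}$. A first call divides the number of terminals by at least $\sqrt\beta$. A second call divides it by at least $\sqrt h$. So the recursion of $\mathrm{Glue}$ has depth $d=O(\delta^{-3})$, and each branch contains $O(\delta^{-2})$ first calls. There are $2^{O(d)}\le\beta$ calls in total.

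At any time, the ground system has at most $m_0(1+O(dh\beta))\le m_0\beta^2$ arcs. Up to constant factors, a first call multiplies the network size by $J\le h^4$, and a second call adds $h\beta^4m_0$ to it. So every network has size at most

$$2^{O(d)}\cdot h^{O(\delta^{-2})}\cdot h\beta^4m_0=m_0\,m^{O(\delta)}.$$

Since $\kappa\le m^{\delta}$, the time outside nested calls of $\mathrm{Solve}$ is also $m_0\,m^{O(\delta)}$.

The nested calls have total size at most $2\beta^3m_0$. Each has size at most $m_0\beta^2/K\le m_0/\sqrt K$. So the recursion of $\mathrm{Solve}$ has depth $O(1/\delta)$, and all its instances together have size $m_0\,\beta^{O(1/\delta)}=m_0\,m^{O(\delta)}$. The bound follows. ∎

If feasibility is unknown, we run the algorithm for its time bound and check the output. We report infeasibility if the algorithm overruns, meets an undefined step, or fails the check. Appendix A reduces general 2VPI systems to Theorem 7.1. Taking $\delta=\log^{-1/8}m$ gives the first bound of Theorem 1.1. Taking a constant $\delta$, together with Appendix B, gives the second.

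**Conclusion.** The sparsifier of [QT25] does not need additive lengths. It needs a way to propagate bounds, a small family of optimal walks to sample against, and layers that imply the hops they replace. Concavity supplies all three. We have not tried to optimize the subpolynomial factor. We leave open a deterministic algorithm, and a comparable exact bound for optimizing a linear objective over a 2VPI system.

## References

[AS80] B. Aspvall and Y. Shiloach. A polynomial time algorithm for solving systems of linear inequalities with two variables per inequality. *SIAM J. Comput.*, 1980.

[BNW22] A. Bernstein, D. Nanongkai and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. *FOCS*, 2022. arXiv:2203.03456.

[CM94] E. Cohen and N. Megiddo. Improved algorithms for linear inequalities with two variables per inequality. *SIAM J. Comput.*, 1994.

[FHS14] L. Foschini, J. Hershberger and S. Suri. On the complexity of time-dependent shortest paths. *Algorithmica*, 2014.

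[Fin24] J. T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. *STOC*, 2024.

[Gus80] D. Gusfield. *Sensitivity analysis for combinatorial optimization*. PhD thesis, UC Berkeley, 1980.

[HJQ25] Y. Huang, P. Jin and K. Quanrud. Faster single-source shortest paths with negative real weights via proper hop distance. *SODA*, 2025.

[HJQ26] Y. Huang, P. Jin and K. Quanrud. Faster negative length shortest paths by bootstrapping hop reducers. *SODA*, 2026.

[HJS26] B. Haeupler, Y. Jiang and T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. 2026.

[HLLZ26] I. M. Hair, G. Z. Li, J. Li and J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346.

[HMNT93] D. S. Hochbaum, N. Megiddo, J. Naor and A. Tamir. Tight bounds and 2-approximation algorithms for integer programs with two variables per inequality. *Math. Program.*, 1993.

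[HN94] D. S. Hochbaum and J. Naor. Simple and fast algorithms for linear and integer programs with two variables per inequality. *SIAM J. Comput.*, 1994.

[JKLS25] S. Jiang, M. Kapralov, L. Li and A. Sidford. Generalized flow in nearly-linear time on moderately dense graphs. arXiv:2510.17740.

[Kar22] A. Karczmarz. Improved strongly polynomial algorithms for deterministic MDPs, 2VPI feasibility, and discounted all-pairs shortest paths. *SODA*, 2022. arXiv:2110.15070.

[KS26] S. Khanna and J. Song. An $n^{2+o(1)}$ time algorithm for single-source negative weight shortest paths. arXiv:2602.16638.

[LLRZ25] G. Z. Li, J. Li, S. Rao and J. Zhang. Shortcutting for negative-weight shortest path. arXiv:2511.12714.

[LLZ26] G. Z. Li, J. Li and J. Zhang. Bellman-Ford in almost-linear time for dense graphs. arXiv:2602.16153.

[Meg83a] N. Megiddo. Applying parallel computation algorithms in the design of serial algorithms. *J. ACM*, 1983.

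[Meg83b] N. Megiddo. Towards a genuinely polynomial algorithm for linear programming. *SIAM J. Comput.*, 1983.

[MPX13] G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. *SPAA*, 2013.

[QT25] K. Quanrud and N. Tajkhorshid. From hop reduction to sparsification for negative length shortest paths. arXiv:2511.18253.

[Sho81] R. Shostak. Deciding linear inequalities by computing loop residues. *J. ACM*, 1981.

## A Reduction to bounded monotone systems

**Monotone form.** We follow [HMNT93]. Replace each variable $x$ by two variables that stand for $x$ and $-x$, and let a bar exchange the two. An inequality in two variables can be written as $aX+bY\le c$ with $a,b>0$. Replace it by

$$aX\le c+b\bar Y\quad\text{and}\quad bY\le c+a\bar X.$$

Replace $aX\le c$ by itself together with $a\bar X\ge-c$. Solutions of the input extend to the new system. Conversely, $x=(X-\bar X)/2$ solves the input, where $X$ stands for $x$. Finally, encode $X\le c$ by the loop $X\le(X+c)/2$, and $X\ge c$ by the loop $X\le2X-c$.

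**A finite box.** Let $n$ now be the number of variables of the monotone system. Let $\Gamma\ge2$ bound all slopes, their inverses, and the absolute values of all intercepts.

Shostak's theorem [Sho81], as stated in [Kar22], says the following. In a feasible monotone system, each finite $\sup x_b$ is the image, under a simple path, of the fixed point of a simple cycle of slope less than $1$. We bound these fixed points from below.

In each strong component, consider the inequalities $d_b\ge\gamma_ed_a$, where $\gamma_e$ is the slope of $e=(a,b)$. They have a solution in $[1,\Gamma^n]$ exactly when no cycle has slope greater than $1$. Using Theorem 7.1 and binary search, find a maximal feasible prefix of these inequalities and a solution $d$. The rescaled slopes $\hat\gamma_e=\gamma_ed_a/d_b$ are at most $1$ on this prefix.

- If the prefix contains all arcs, let $\eta$ be the least positive value of $1-\hat\gamma_e$, or $1$ if there is none. Every cycle of slope less than $1$ has slope at most $1-\eta$.
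- Otherwise the next arc closes a cycle of slope $1+\eta>1$, which Dijkstra's algorithm finds using the rescaled slopes. The fixed point of this cycle is a lower bound on one variable. Hence all variables of the component are at least $-\Gamma^{O(n)}/\min\{\eta,1\}$ in every solution.

In both cases, if the system is feasible, the fixed points in question are at least $-\Gamma^{O(n)}/\min\{\eta,1\}$. Repeat the computation in the mirror. We obtain $M\ge\Gamma^{2n}$ such that $\sup x_b>-M$ and $\inf x_b<M$ for all $b$.

Taking maxima and minima of solutions gives solutions $l\le u$ with $u\ge-M$ and $l\le M$. Apply Lemma 3.1 to this neutral system with $y\equiv M$. Each resulting value is $u_b$, or is $f_W(M)\ge-\Gamma^{2n}$ for a simple path $W$. So a feasible system has a solution in $[-M,M]^n$, and we may impose that box.

## B Encoding lengths

Let $\delta$ be constant and let the input be rational. Call a step *tame* if the numbers it computes are at most $m^{O(1)}$ times as long as the longest number it is given. A composition of a constant number of tame steps is tame.

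**Propagation.** Polynomially many successive propagations evaluate walks of polynomial length at given numbers. So they form one tame step.

**Search.** Removing the links and rescaling are tame. We let each recursive search start from the whole interval $[0,1]$. The caller itself answers any query that falls outside its current interval.

Every arc of a recursive instance represents a walk in the original plain system. An arc that represents more than one original arc is created at a fresh source or sink, so none of its later copies lies on a cycle. Each level of recursion adds only one simple path of a chain to such arcs on any given walk. By induction, these arcs represent $m^{O(1)}$ original arcs in total along any walk. Thus all path maps have polynomial length.

Within one call, each query is obtained by pulling a number back through at most $\log Q$ path maps. That number is a crossing point of path maps or of the constants $0$ and $1$, a query of a recursive call, or a number from one of the two uses of Lemma 4.3. Each use of Lemma 4.3 consists of a constant number of tame steps. Pulling back adds only polynomially many bits at each level of recursion. So the search is tame.

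**Gluing.** After each terminal in Lemma 4.6, the box consists of the extreme solutions of a system defined by the input box, routes of the input, and identity arcs. By Cramer's rule, lengths do not accumulate over the terminals. The same reasoning applies to the output of $\mathrm{Solve}$.

Each call of $\mathrm{Glue}$ composes a constant number of tame steps with its recursive calls. Independent trials, charts and links do not feed into one another. Both recursions have constant depth, and the number $M$ of Appendix A has polynomial length. Hence all numbers have polynomial length. On infeasible inputs, we also stop if this length bound is exceeded. ∎
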